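# The generic Conley conjecture holds on every closed symplectic manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every closed symplectic manifold a $C^\infty$-generic Hamiltonian diffeomorphism has infinitely many periodic points. A counterexample would give an open set of maps with finitely many periodic points, all hyperbolic and without homoclinic orbits. We show that at each such point the Floer product and coproduct have the same leading term, up to a sign independent of the point. This contradicts the identity $\langle 1,1\rangle=0$ in quantum cohomology.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n>0$. On many such manifolds every Hamiltonian diffeomorphism has infinitely many periodic points [Gi, GG3]. An irrational rotation of $S^2$ shows that this fails in general. The *generic Conley conjecture* asserts that on every $M$ it holds for a $C^\infty$-generic Hamiltonian diffeomorphism.

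The best previous results are the following.

* Ginzburg and Gürel [GG1] proved the conjecture in several cases, including $H_{\rm odd}(M;\mathbb Q)\ne0$ and minimal Chern number at least $n+1$.
* Sugimoto [Su] proved it if $n$ is odd, or $H_{\rm odd}(M;\mathbb Q)\neq0$, or the minimal Chern number is greater than $1$.
* Bai, Shelukhin, Wilkins and Xu [BSWX] proved it in 2026 when a suitable class of degree greater than $n$ has undeformed quantum Steenrod power. This gives examples beyond Sugimoto's, such as the monotone $\mathrm{Bl}_6\mathbb{CP}^2\times\mathrm{Bl}_6\mathbb{CP}^2\times\mathbb{CP}^2$. They also note that torsion in $H^*(M;\mathbb Z)$ suffices.

We remove all hypotheses on $M$. Call a periodic point *contractible* if it lies on a contractible periodic orbit of some period, not necessarily the minimal one.

**Theorem 1.** *For every closed $(M,\omega)$ and every $p$, the set of Hamiltonian diffeomorphisms with at least $p$ contractible periodic points contains a $C^\infty$-open and dense subset of $\mathrm{Ham}(M,\omega)$. Hence a $C^\infty$-generic Hamiltonian diffeomorphism has infinitely many contractible periodic points.*

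**Method.** We start from the idea used by Batoréo [Ba] on surfaces, which has its roots in [SZ]. If a system has only finitely many periodic orbits, all hyperbolic, then the Floer differentials of its iterates vanish. The same few orbits therefore compute the Floer homology of all iterates. In [Ba] and [Su] the contradiction comes from the grading. For minimal Chern number one the grading is too coarse, and we use those orbits to compute the Frobenius algebra structure instead.

The main new result is Proposition 4. Its proof borrows the crossing energy idea of Ginzburg and Gürel [GG2], a monotonicity argument in the spirit of Struwe [St], and the rotation trick from excision in index theory [DK, §7.1]. The role of the quantum Euler class is suggested by Abrams [Ab].

Like the earlier results for general $M$, we use virtual techniques. We work with Kuranishi structures over $\mathbb Q$ [FO, FOOO1–3]. The facts needed are recalled in §3.1 and §7.1.

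## 2. Reduction to a hyperbolic system

We identify orbits with their graphs in $\mathbb R/\mathbb Z\times M$. Consider the following data:

* a $1$-periodic Hamiltonian $H$ with contractible hyperbolic $1$-periodic orbits $x_1,\dots,x_m$ whose unstable bundles are orientable;
* open neighbourhoods $U_i'\Subset U_i$ of $x_i$, with the $\overline U_i$ pairwise disjoint;
* a number $\epsilon>0$ and smooth functions $f_i\ge0$ on $\mathbb R/\mathbb Z\times M$, with $f_i=0$ near $x_i$ and $f_i=\epsilon$ outside $U_i'$.

**Theorem 2.** *The following cannot both hold for all $i$ and all $\sigma\in[-1,1]$.*

**(D1)** *For every $k$, the only contractible $k$-periodic orbits of $H+\sigma f_i$ are the iterates $x_1^k,\dots,x_m^k$.*

**(D2)** *The only orbit of $H+\sigma f_i$ that lies in $\overline U_i$ for all sufficiently large $|t|$ is $x_i$.*

*Proof that Theorem 2 implies Theorem 1.* Any finite set of periodic orbits can be made nondegenerate, hence persistent, by a small perturbation. So if Theorem 1 fails, there is a nonempty open set $\mathcal U\subset\mathrm{Ham}(M,\omega)$ on which the number of contractible periodic points is bounded.

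Choose $\phi\in\mathcal U$ maximizing this number. Perturb it, keeping these points, so that their $3$-jets are generic. By the Birkhoff–Lewis–Moser theorem [Mo], a non-hyperbolic periodic orbit with generic $3$-jet has infinitely many periodic orbits in every neighbourhood. So all contractible periodic points of $\phi$ are hyperbolic. This step is as in [GG1, Su].

Let $H$ generate $\phi$. Choose $q$ so that each of these points lies on a contractible $q$-periodic orbit with orientable unstable bundle. These orbits all have Lefschetz index $(-1)^n$, so their Conley–Zehnder indices have the same parity. This has two consequences.

First, the Floer differential vanishes, so there are exactly $\dim H_*(M;\mathbb Q)$ such orbits. By the Arnold inequality for $\phi$ [FO], they are all iterates of contractible $1$-periodic orbits $x_1,\dots,x_m$.

Second, $\pi_1(M)$ is finite. Indeed, if $\pi_1(M)$ is infinite, every nondegenerate Hamiltonian has a contractible orbit of index $1-n$ [OP, Theorem 5.9]. It also has one of index $n$, and these indices have different parities.

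Thus all periodic points are contractible. It follows that no element of $\mathcal U$ has an orbit homoclinic to a hyperbolic fixed point. Otherwise a small perturbation would make that orbit transverse, and the Birkhoff–Smale theorem would give infinitely many periodic points.

Choose the $U_i$ small, and then the $f_i$ small in $C^\infty$. The maps generated by $H+\sigma f_i$ lie in $\mathcal U$ and retain the orbits $x_j$, so maximality gives (D1). By hyperbolicity, an orbit that stays in $\overline U_i$ for large $|t|$ converges to $x_i$ in both directions, which gives (D2).

Finally replace $H_t$ and $f_{i,t}$ by $qH_{qt}$ and $qf_{i,qt}$, and the neighbourhoods by their preimages. The unstable bundles are now orientable, contradicting Theorem 2. ∎

From now on we assume (D1) and (D2) and derive a contradiction.

## 3. Three structure constants

### 3.1. Floer theory

Let $\Lambda$ be the field of series $\sum a_jT^{c_j}$ with $a_j\in\mathbb Q$ and real $c_j\to+\infty$. Write $\operatorname{val}$ for the lowest exponent, $O(T^c)$ for terms of valuation at least $c$, and $\Lambda_+$ for the elements of positive valuation. Let $Q$ be the quantum cohomology of $M$ over $\Lambda$, with its Poincaré pairing.

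Our convention is $\omega(\cdot,X_H)=dH$. Let $S$ be a genus zero surface with cylindrical ends. Let $K$ be a Hamiltonian-valued one-form on $S$, standard and nondegenerate on the ends. Put
$$\Omega=\omega-dK,\qquad \mathcal E(u)=\int_S u^*\Omega ,$$
where $u$ is viewed as a section of $S\times M$.

Counting index zero solutions of $(du-X_K)^{0,1}=0$ with weight $T^{\mathcal E(u)}$ defines an operation on Floer homology, independent of the interior data. The PSS maps identify every Floer homology group with $Q$. Under these identifications a cylinder gives the identity and a pair of pants gives the quantum product. The reversed pair of pants gives the dual coproduct $\Delta$ [PSS, FO, FOOO1].

By (D1), for $H\pm f_i$ and any period $k$, all generators have the same parity. So the differentials vanish and the orbits form a basis of $Q$. Thus $Q$ is a purely even commutative Frobenius algebra of dimension $m$.

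The coproduct followed by the product is multiplication by the quantum Euler class $\mathbf e=\sum_j a_ja_j^\vee$, where $a_j$ and $a_j^\vee$ are dual bases. The trace of multiplication by $a$ is $\langle\mathbf e,a\rangle$. Hence
$$\text{if $\mathbf e$ is invertible, then}\quad\operatorname{Tr}(\mathbf e^{-1})=\langle1,1\rangle=0. \tag{1}$$

### 3.2. The surfaces

We use two model surfaces $X$. Each is a copy of $\mathbb C$ with a function $w=s+\sqrt{-1}\,t$ and a radius function $\varrho$.

* **The cone:** $w=z^2$ and $\varrho=|z|^2$.
* **The dislocation:** $w=z+\frac1{2\pi}\log z$ and $\varrho=|z|$. Here $t$ is defined modulo $1$.

Call $\{\varrho\le1\}$ the *core*. Outside the core, $w$ is a local holomorphic coordinate and we use its flat metric. There $|\nabla\varrho|\le2$ and $|s|\le2\varrho$.

Let $k$ be a large integer. In the cone, the region $|t|\le k/2$ has two upper and two lower boundary lines. Glue each upper line to a lower line, preserving $s$. There are two ways to do this, and they give two pairs of pants:

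* $P_k$ has two ends of length $k$ at $s=-\infty$ and one end of length $2k$ at $s=+\infty$;
* $P_k^\vee$ has one end of length $2k$ at $s=-\infty$ and two ends of length $k$ at $s=+\infty$.

In the dislocation, use the branch $0<\arg z<2\pi$, keep the region between the lines $t=\pm k/2$, and glue these lines. The result is a cylinder $Z_k$ with an end of length $k$ at $s=-\infty$ and an end of length $k+1$ at $s=+\infty$. In all cases the ends at $s=-\infty$ are inputs.

We use one-forms $K=H_{s,t}\,dt$ and almost complex structures $J_t$, both $1$-periodic in $t$. They are smooth at the cone point. In the dislocation we cut $K$ off inside the core and extend $J$ over the core. On the flat part, a solution satisfies
$$u^*\Omega=\big(|\partial_su|^2-\partial_sH_{s,t}(u)\big)\,ds\wedge dt. \tag{2}$$
The core of the dislocation contributes at least $-C$ to $\mathcal E$, with $C$ independent of $k$.

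### 3.3. Almost diagonal operations

Let $y_i^k\in Q$ be the class of $x_i^k$ in the Floer homology of $H+f_i$. Let $\eta_i^k\in Q^*$ be the coefficient of $x_i^k$ in the Floer homology of $H-f_i$. We use the same orientation of $x_i^k$ in both. Define
$$\lambda_{i,k}=\eta_i^{k+1}(y_i^k),\qquad \alpha_{i,k}=\eta_i^{2k}(y_i^ky_i^k),\qquad \beta_{i,k}=(\eta_i^k\otimes\eta_i^k)(\Delta y_i^{2k}).$$
A hat over one of these numbers means that it is multiplied by some element of $1+\Lambda_+$. This does not change its leading term.

**Lemma 3.** *There is a constant $C$ such that for large $k$ the $y_i^k$ form a basis of $Q$, and*
$$\begin{aligned}
y_i^k&=\hat\lambda_{i,k}\,y_i^{k+1}+O(T^{\epsilon k-C}),\\
y_i^ky_j^k&=\delta_{ij}\,\hat\alpha_{i,k}\,y_i^{2k}+O(T^{\epsilon k}),\\
\mathbf e\,y_i^{2k}&=\hat\alpha_{i,k}\hat\beta_{i,k}\,y_i^{2k}+O(T^{\epsilon k}).
\end{aligned}$$
*The errors refer to coordinates in the basis on the right. Moreover $|\operatorname{val}\lambda_{i,k}|\le C$, and $\alpha_{i,k},\beta_{i,k}$ have nonnegative valuation.*

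*Proof.* Compute $\eta_j^k(y_i^k)$ with a monotone linear homotopy from $H+f_i$ to $H-f_j$. If $i\ne j$, then $f_i+f_j\ge\epsilon$ everywhere, so (2) gives $\mathcal E\ge\epsilon k$. If $i=j$, then $\mathcal E\ge0$, with equality only for the stationary solution, which is regular.

So the matrix $(\eta_j^k(y_i^k))$ has diagonal entries in $1+\Lambda_+$, and its other entries are $O(T^{\epsilon k})$. It is invertible, and its inverse has the same form. Thus the $y_i^k$ form a basis, and we can compute coordinates using the $\eta_j^k$.

Use monotone homotopies on $P_k$ and $P_k^\vee$ in the same way. The numbers $\eta_l^{2k}(y_i^ky_j^k)$ and $(\eta_j^k\otimes\eta_l^k)(\Delta y_i^{2k})$ have nonnegative valuation. Unless $i=j=l$, we can decrease the Hamiltonian by at least $\epsilon$ along a whole end of length $k$, so the valuation is at least $\epsilon k$. This gives the last two formulas.

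On $Z_k$ the same estimates hold with a loss of $C$, which gives the first formula. Reversing the sign of the logarithm gives the same bounds for the inverse change of basis. The product of the two matrices is the identity, so $\operatorname{val}\lambda_{i,k}\le C$. ∎

The estimate for $\eta_j^k(y_i^k)$ holds even if the two factors are defined with unrelated auxiliary choices. Hence changing the almost complex structures or the perturbations changes $\lambda,\alpha,\beta$ only by factors in $1+\Lambda_+$ and errors $O(T^{\epsilon k-C})$. We may therefore make these choices freely when proving the next result.

**Proposition 4.** *For every $E>0$ there is $k_0$ such that for all $k\ge k_0$ and all $i$,*
$$\lambda_{i,k+1}=\pm\hat\lambda_{i,k}+O(T^E),\qquad \beta_{i,k}=\mathrm{sg}_k\,\hat\alpha_{i,k}+O(T^E),$$
*where the sign $\mathrm{sg}_k\in\{\pm1\}$ does not depend on $i$.*

## 4. Proof of Theorem 2 from Proposition 4

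**Step 1: valuations are eventually affine in $k$.** By Lemma 3 and Proposition 4, $\operatorname{val}\lambda_{i,k}$ equals a constant $a_i$ for large $k$. For $0\ne v\in Q$, write $v=\sum_i c_{i,k}y_i^k$ and put
$$\nu_k=\min_i\operatorname{val}c_{i,k},\qquad b_k=\min\{a_i:\operatorname{val}c_{i,k}=\nu_k\}.$$
By Lemma 3,
$$c_{i,k+1}=\hat\lambda_{i,k}c_{i,k}+O(T^{\nu_k+\epsilon k-C}).$$
So for large $k$ we have $\nu_{k+1}=\min_i(\operatorname{val}c_{i,k}+a_i)$. The indices attaining this minimum are exactly those with $\operatorname{val}c_{i,k+1}=\nu_{k+1}$. It follows that
$$b_{k+1}\le\nu_{k+1}-\nu_k\le b_k.$$
Since $b_k$ takes finitely many values, it is eventually constant. Thus $\nu_k$ is eventually affine in $k$, and $\nu_{2k}-2\nu_k$ is eventually equal to a constant $d$.

**Step 2: $\mathbf e$ is invertible.** If not, there is an idempotent $v\ne0$ with $\mathbf e^mv=0$. By Lemma 3,
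$$v=v^2=\sum_i c_{i,k}^2\,\hat\alpha_{i,k}\,y_i^{2k}+O(T^{2\nu_k+\epsilon k}).$$
By Step 1, for each large $k$ some $i$ satisfies $\operatorname{val}(c_{i,k}^2\alpha_{i,k})=2\nu_k+d$. Then $\operatorname{val}\alpha_{i,k}\le d$. Proposition 4 with $E>d$ gives $\operatorname{val}\beta_{i,k}\le d$.

The $i$-th coordinate of $\mathbf e^mv$ is
$$c_{i,k}^2\,\hat\alpha_{i,k}(\hat\alpha_{i,k}\hat\beta_{i,k})^m+O(T^{2\nu_k+\epsilon k}).$$
It is nonzero once $\epsilon k>(2m+1)d$, a contradiction.

**Step 3: the trace is nonzero.** Let $d'$ be the valuation of the determinant of multiplication by $\mathbf e$. For large $k$, Lemma 3 gives $\sum_i\operatorname{val}(\alpha_{i,k}\beta_{i,k})=d'$, and
$$\operatorname{Tr}(\mathbf e^{-1})=\sum_i(\hat\alpha_{i,k}\hat\beta_{i,k})^{-1}+O(T^{\epsilon k-2d'}).$$
Apply Proposition 4 with $E>d'$. Every summand has valuation at most $0$, and its leading coefficient has sign $\mathrm{sg}_k$. So the leading terms cannot cancel, and $\operatorname{Tr}(\mathbf e^{-1})\ne0$. This contradicts (1). ∎

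It remains to prove Proposition 4. The surfaces $P_k$ and $P_k^\vee$ agree on a large disc around the core, and so do $Z_k$ and $Z_{k+1}$. We show that this disc determines the leading term of the count.

## 5. Confinement near a hyperbolic orbit

Fix $i$ and drop it from the notation. We use $K=(H_t+\sigma(s)f_t)\,dt$, with $\sigma$ decreasing from $1$ to $-1$. By (2), on the flat part solutions satisfy
$$u^*\Omega=\big(|\partial_su|^2+|\sigma'|\,f(u)\big)\,ds\wedge dt. \tag{3}$$

### 5.1. Linear operators

The unstable bundle of $x$ is trivial. So we can choose a $1$-periodic family of Darboux charts centred at $x(t)$ in which the linearized flow is
$$\dot q=B(t)q,\qquad\dot p=-B(t)^{\mathsf T}p, \tag{4}$$
with the $q$-directions unstable. Take the charts inside $U'\cap\{f=0\}$, and take $J_t$ standard in them. The notation $|u|<r$ means that $u$ lies in the ball of radius $r$ in the chart.

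In the chart, Floer's equation reads
$$Du=F(t,u),\qquad D=\partial_s+A,\qquad |F(t,u)|\le C|u|^2,$$
where $A$ is the usual self-adjoint asymptotic operator. By hyperbolicity, $A:H^1(\mathbb R)\to L^2(\mathbb R)$ is invertible. Fourier transform in $s$ shows that $D:H^1(\mathbb R^2)\to L^2(\mathbb R^2)$ is invertible.

As an operator with values in $(0,1)$-forms, $D$ extends naturally over the cone point. On the dislocation, extend it over the core as any real Cauchy–Riemann operator. We obtain operators $D_X$ and $D_S$, where $S$ is any of the surfaces built from $X$.

Patching the inverse on $\mathbb R^2$ with a slowly varying partition of unity shows that $D_X$ is Fredholm. By unique continuation we can choose

* a subspace $\mathcal V\subset H^1$ cut out by finitely many integral conditions on the core, and
* a finite-dimensional space $\Psi$ of smooth $(0,1)$-forms supported in the core,

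such that
$$G_X:\mathcal V\oplus\Psi\to L^2,\qquad(\xi,\psi)\mapsto D\xi-\psi$$
is an isomorphism.

Define $G_S$ by the same formula. Patch $G_X^{-1}$ with the inverse on $\mathbb R^2$, using cutoffs that are constant on the core and have gradient $O(1/k)$. This gives left and right inverses of $G_S$ up to errors $O(1/k)$. So $G_S$ is invertible for large $k$, with uniformly bounded inverse.

Fix $r>0$ so small that $|F(t,u)|\le|u|/(10\|G^{-1}\|)$ for $|u|\le r$, for all these operators $G$.

### 5.2. Confinement

We need two facts.

**(A)** There are $\delta,t_*>0$ with the following property, for all constants $\sigma\in[-1,1]$. If a path $\gamma$ lies in $\overline U$ and satisfies $|\dot\gamma-X_{H+\sigma f}|\le\delta$ for $|t-t_0|\le t_*$, then $|\gamma(t_0)|<r/2$.

Indeed, a limit of counterexamples would be a complete orbit in $\overline U$ other than $x$, contradicting (D2).

**(B)** There is $\hbar>0$, smaller than the area of every nonconstant $J_t$-holomorphic sphere, with the following property. A solution on a flat unit disc with $\int|\partial_su|^2<\hbar$ satisfies $|\partial_tu-X_{H+\sigma f}|\le\delta$ at the centre.

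This is the standard small-energy estimate. It is uniform for functions $\sigma(s)$ in a $C^\infty$-bounded family.

The next lemma is where the absence of homoclinic orbits enters.

**Lemma 5.** *For every $c>0$ there is $\ell_0$ with the following property. Let $u$ solve Floer's equation on a flat square of side $2\ell\ge2\ell_0$ on which $\sigma'\le-c/\ell$. If $\int u^*\Omega<\hbar$, then $|u|<r/2$ at the centre.*

*Proof.* Put the centre at the origin; the estimates are uniform in the resulting time shift. By (3), there is $s_0$ with $|s_0|\le\ell-1$ such that
$$\int|\partial_su(s_0,t)|^2\,dt\le\hbar/\ell,\qquad\int f(u(s_0,t))\,dt\le\hbar/c .$$

We claim that, for large $\ell$, $u(s_0,t)\in U'$ for all $|t|\le\ell/2$. Otherwise let $\ell\to\infty$, translate by integer times, and pass to a limit. We obtain a complete orbit $\gamma\neq x$ of some $H+\sigma f$ with $\int_{\mathbb R}f(\gamma)\,dt<\infty$. Each visit to the complement of $U$ contributes a definite amount to this integral. So $\gamma$ lies in $U$ for large $|t|$, contradicting (D2).

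Choose a smooth function $g$ that is $0$ on $U'$ and $1$ near the complement of $U$. Then $|dg|^2\le Cf$. By (3) and Cauchy–Schwarz,
$$\iint|\partial_s\,g(u)|\le C(\hbar\ell/c)^{1/2}\hbar^{1/2}=O(\sqrt\ell).$$
Call $t\in[-\ell/3,\ell/3]$ *bad* if $u(s,t)\notin U$ for some $|s|\le\ell-1$. By (B), $\partial_tu$ is bounded. So if $t$ is bad, then $\int|\partial_s\,g(u(s,t'))|\,ds\ge1$ for all $t'$ in an interval of fixed length around $t$. The bad values are therefore covered by $O(\sqrt\ell)$ unit intervals.

For large $\ell$ there are thus closed intervals of length $t_*$, one on each side of $0$, with no bad values. Let $I$ be their convex hull. The set of $s\in[-\ell+1,\ell-1]$ with $u(\{s\}\times I)\subset U$ is open and contains $s_0$. It is closed by (A) and (B). So it contains $0$, and (A) finishes the proof. ∎

## 6. Cutting along rings

### 6.1. Constants

Let $C_0$ be such that the core contributes at least $1-C_0$ to $\mathcal E$. Put $h=\hbar/20$ and $h_0=h/4$. Given $E$, choose $N$ with $Nh_0\ge E+C_0$. We then choose $R$ large, and finally $k$ large. The symbol $o(1)$ refers to $R\to\infty$ with $N$ fixed, uniformly in $k$.

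Put $L=20(N+1)R$ and $\sigma(s)=\sigma_0(s/L)$. Here $\sigma_0$ is a fixed smooth nonincreasing function, equal to $-s/2$ on $[-1,1]$ and to $\mp1$ for $\pm s\ge3$.

For $1\le j\le N$ let $d_j=\varrho-10jR$. The $j$-th *ring* is $A_j=\{|d_j|\le R\}$, and its *collar* is $\{|d_j|\le2\}$. For large $k$ all rings lie in the part common to $X$ and $S$. Choose $[0,1]$-valued smooth functions of $d_j$ as follows:

* $\kappa_j$ is $0$ for $d_j\le-1$ and $1$ for $d_j\ge1$;
* $\gamma_j$ is $1$ for $|d_j|\le1$ and is supported in the collar;
* $\chi_j$ is $1$ for $|d_j|\le2R$ and is supported in $|d_j|\le3R$.

Define the local energies
$$e_j(u)=\int\chi_j\,u^*\Omega,\qquad e_j^\pm(u)=\int_{\pm d_j>0}\chi_j(1-\gamma_j)\,u^*\Omega .$$
For stable maps these integrals include the sphere components, so they are continuous in the Gromov topology.

### 6.2. A deformation of Floer's equation

Choose a smooth function $\vartheta:\mathbb R\to[0,\pi/2]$ equal to $\pi/2$ on $(-\infty,5h]$ and to $0$ on $[6h,\infty)$. For a parameter $\tau\in[0,1]$, put $\theta_j=\tau\,\vartheta(e_j(u))$.

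The unknowns are a map $u:S\to M$ and auxiliary fields $(v_j,\psi_j)\in\mathcal V\oplus\Psi$ on $X$, for $1\le j\le N$. We impose the open condition
$$|u|<r\text{ on }A_j\quad\text{whenever}\quad e_j(u)\le7h. \tag{5}$$
Let $\mathcal R_j$ be the rotation of $\mathbb C^n\oplus\mathbb C^n$ through the variable angle $\theta_j\kappa_j$:
$$\mathcal R_j(u,v)=\big(u\cos(\theta_j\kappa_j)-v\sin(\theta_j\kappa_j),\ u\sin(\theta_j\kappa_j)+v\cos(\theta_j\kappa_j)\big).$$

The equations are as follows. Off the collars, $u$ solves Floer's equation. Off the $j$-th collar, $Dv_j=\psi_j$. On the $j$-th collar,
$$\mathcal R_j^{-1}D\,\mathcal R_j(u,v_j)=\big((1-\gamma_j\sin\theta_j)F(t,u),\,0\big). \tag{6}$$
If $\theta_j=0$, then (6) is Floer's equation for $u$ together with $Dv_j=0$. In that case it makes sense without the chart, and $(v_j,\psi_j)=0$ because $G_X$ is invertible.

"Solution" will include stable solutions, with sphere bubbles and broken Floer cylinders.

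**Lemma 6.** *For large $R$, every solution has the following properties.*

(a) *If $|u|<r$ on $A_j$, then $(v_j,\psi_j)$ is bounded in terms of $R$. Moreover $u$ and $v_j$ are exponentially small in $R$, in the $C^1$ norm, on $|d_j|\le R/2$.*

(b) *If $e_j\le10h$, then $|u|<r/2$ on $A_j$ and $e_j=e_j^-+e_j^++o(1)$.*

*Proof.* (a) Let $\zeta$ be a cutoff supported in $A_j$ and equal to $1$ for $|d_j|\le R-1$. Both components of $\xi=\mathcal R_j(\zeta u,v_j)$, viewed on $X$, lie in $\mathcal V$. They satisfy
$$|D\xi-(0,\psi_j)|\le\zeta|F(t,u)|+C|d\zeta|\,|u|.$$
The weight $\Theta=\exp(-c\min(|d_j|,R))$ is constant on the core, and $|d\Theta|\le2c\,\Theta$. Apply the bound on $G_X^{-1}$ to $\Theta\xi$. For a small fixed $c>0$, the terms involving $d\Theta$ and $F$ can be absorbed into the left side. We get
$$\|\Theta\xi\|_{H^1}+e^{-cR}|\psi_j|\le CRe^{-cR}.$$
So $\xi$ is exponentially small in $L^2$ on $|d_j|\le3R/4$. Interior elliptic estimates give (a).

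(b) Suppose $\theta_j=0$. Then the integrand of $e_j$ is nonnegative, and there are no bubbles on $|d_j|\le2R$. Apply Lemma 5 to squares centred at points of $A_j$, with $\ell=R/10$ and $c=1/(400(N+1))$.

Suppose $\theta_j\neq0$. Then (5) and (a) handle the region $|d_j|\le R/2$, and show that the collar contributes $o(1)$ to $e_j$. The squares centred at the other points of $A_j$ miss the collar, so Lemma 5 applies to them.

In both cases the formula for $e_j$ now follows from (a). ∎

By (b), condition (5) survives limits. It is also automatic when $\tau=0$, so at $\tau=0$ we have the usual Floer moduli space. By (a), the modified collars contribute $o(1)$ to $\mathcal E$ and carry no bubbling. Hence the solutions with bounded $\mathcal E$ and $\tau\in[0,1]$ form a compact space.

### 6.3. Pieces

Now take $\tau=1$. Suppose that $\theta_j=\pi/2$, and write $\mathcal R_j(u,v_j)=(u^{\rm in},u^{\rm out})$. Then:

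* $u^{\rm in}$ lives on $X$, and equals $u$ for $d_j\le-1$ and $-v_j$ for $d_j\ge1$;
* $u^{\rm out}$ lives on $S$, and equals $v_j$ for $d_j\le-1$ and $u$ for $d_j\ge1$.

Equation (6) becomes
$$Du^{\rm in}=\mathbf 1_{d_j<0}(1-\gamma_j)F(t,u^{\rm in}),\qquad Du^{\rm out}=\mathbf 1_{d_j>0}(1-\gamma_j)F(t,u^{\rm out}).$$
So the system splits exactly into an inner system and an outer system. We call this *cutting at $j$*.

For $0\le a<b\le N+1$, the *piece* $[a,b]$ is the system obtained by cutting at $a$ and $b$ and keeping the part in between. There is no cut at $0$ or at $N+1$. The main field of a piece is $M$-valued between the two cuts and $\mathbb C^n$-valued beyond them. The piece retains the fields $v_j$ and the rule for $\theta_j$ for $a<j<b$.

At a cut we require the main field to have norm less than $r$ on the retained half of the ring and on the collar. We also require the *end energies* $e_a^+$ and $e_b^-$ to be at most $2h$.

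**For $b\le N$, the piece $[a,b]$ depends only on $X$, not on $S$.**

Given a solution of a piece, set the discarded fields equal to zero and undo the rotations. This gives a map $u$ equal to $x$ beyond the cuts. Lemma 6 applies to it, so the pieces also have compact solution spaces at bounded energy. Define the energy $\mathcal E$ of the piece using this map, omitting the core if $a\ge1$. Energy is additive under cutting, because in the chart $\Omega$ has a primitive that vanishes along $x$.

Put $\mu_j=\max(e_j^-,e_j^+,e_j/5)$. By Lemma 6(b), $\mu_j\le2h$ implies $e_j\le4h+o(1)$, so that $\theta_j=\pi/2$ on a neighbourhood of the solution. Call ring $j$ *free* if $\mu_j\le h$.

Cutting identifies the solutions of $[a,b]$ for which $j$ is free with the pairs of solutions of $[a,j]$ and $[j,b]$ whose end energies at $j$ are at most $h$. To see that every such pair occurs, undo the rotation. Lemma 6 gives $|u|<r$ on $A_j$ and $e_j\le2h+o(1)$, so the required angle is indeed $\pi/2$.

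Let $\mathcal E^*=\mathcal E+C_0$ if $a=0$, and $\mathcal E^*=\mathcal E$ otherwise.

**Lemma 7.** *A solution of $[a,b]$ with $\mu_j\ge h$ for all $a<j<b$ satisfies $\mathcal E^*\ge(b-a-1)h_0$. If $a\geq1$ and $b=a+1$, equality holds only for the zero solution, which is regular. When $b=N+1$, we assume here that the ends are asymptotic to iterates of $x$.*

*Proof.* By (3) and Lemma 6(a), we always have $e_j\ge e_j^-+e_j^+-o(1)$. So $\mu_j\ge h$ gives $e_j\ge h/2$. The $\chi_j$ have disjoint supports, hence
$$\mathcal E^*\ge(b-a-1)h/2-o(1).$$
If $a=0$, the choice of $C_0$ absorbs the error. This proves the bound except when $a\ge1$ and $b=a+1$.

In that case suppose $\mathcal E\le0$. Then $\int|\partial_su|^2=o(1)$, including on any broken cylinders, and there are no bubbles. By (B) and Lemma 6(a), $|\partial_tu-X_{H+\sigma f}|\le\delta$ everywhere outside the core.

For $s\ll0$ the map lies in $U$. Let $s$ increase, passing through any broken cylinders. By (A), the map can never reach $\partial U$. Hence $|u|<r/2$ everywhere. A broken cylinder in the chart has zero energy, so none occurs.

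The main field $\xi$ now solves $G(\xi,\psi)=\chi F(t,\xi)$, where $0\le\chi\le1$ and $G$ is $G_X$ or $G_S$. The choice of $r$ forces $(\xi,\psi)=0$. The linearization there is $G$, which is invertible. ∎

## 7. Counting

Let $(S,S')$ be $(P_k,P_k^\vee)$ or $(Z_k,Z_{k+1})$. We count only solutions with $\mathcal E^*\le Nh_0$, so all moduli spaces needed below have bounded energy.

### 7.1. Perturbations

We recall the construction of multisections [FO, FOOO2, FOOO3] in the form we need. For a reference solution $c$, stabilize its sphere components. Choose a finite-dimensional obstruction space $E_c$ of smooth $(0,1)$-forms, compactly supported away from the nodes. On a neighbourhood $W_c$ of $c$, each $\xi_c\in E_c$ defines an inhomogeneous term with finitely many weighted branches. One adds to the equation a finite sum $\sum_c\varphi_c\xi_c$, where $\varphi_c$ is a cutoff supported in $W_c$.

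Suppose that at every solution the spaces $E_c$ with $\varphi_c>0$ span the cokernel. Then for generic small $\xi_c$, every branch is transverse on every stratum. The perturbed solution set is empty in negative dimension, a finite weighted set in dimension zero, and a weighted cobordism in dimension one. Floer cylinders are perturbed first, by induction on energy, and their terms are transplanted to the ends of $S$.

This construction applies to the system of §6, for the following reasons.

* The auxiliary fields contribute the fixed invertible operator $G_X$. We allow the obstruction spaces to have components in these fields.
* The coupling has order zero, and it is supported in collars where no bubbling occurs. So the equation near every node and end is the usual one.
* The angles $\theta_j$ are finitely many parameters. They are determined by the $e_j$, which are integrals over the curve of smooth two-forms on $S\times M$. This adds only a finite-rank term to the linearization.

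We choose all perturbations after fixing $N$, $R$ and $k$. By compactness, we can take them so small that the estimates used in §6.3 remain valid. We need one further property.

**Lemma 8.** *There are arbitrarily small perturbations of the pieces, transverse where the end energies are at most $h$, such that:*

1. *for $b\le N$, the perturbation of $[a,b]$ is the same for $S$ and $S'$;*
2. *near any solution for which ring $j$ is free, the perturbed equation for $[a,b]$ is the product of those for $[a,j]$ and $[j,b]$, with the product weights.*

*Proof.* Let $Y_{ab}$ be the set of solutions of $[a,b]$ with end energies at most $3h/2$ and with $\mu_j\ge3h/2$ for $a<j<b$. It is compact at bounded energy. For $b=N+1$ we allow all asymptotic orbits, and we treat $S$ and $S'$ separately.

Cover $Y_{ab}$ by finitely many sets $\{\varphi_c>0\}$ on which $E_c$ spans the cokernel. Choose them so that $\mu_j>5h/4$ on $W_c$ for all $a<j<b$.

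Now consider a configuration of any piece. For each subpiece $[a',b']$ that splits off, including the piece itself, add the terms $\varphi_c\xi_c$ chosen for $Y_{a'b'}$, evaluated on that subpiece. For each cut $j$ made in splitting it off, multiply these terms by smooth cutoffs of $e_j^-$, $e_j^+$ and $e_j/5$. Take these cutoffs equal to $1$ up to $3h/2$ and supported below $2h$. By §6.3, each term is switched off before its subpiece ceases to split off, so the perturbation is well defined. The terms coming from Floer cylinders depend only on the ends of $u$, so they belong to the outermost piece.

Cut a solution at all rings with $\mu_j<3h/2$. The resulting subpieces lie in the sets $Y_{a'b'}$. The linearization is block diagonal, because the angles at these rings are locally constant. So the active obstruction spaces span its cokernel. A generic choice of the finitely many $\xi_c$ therefore gives transversality for all pieces at once.

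Suppose $j$ is free. Then no active term comes from a subpiece containing $j$ in its interior, and the cutoffs at $j$ are identically $1$ nearby. Every active term thus involves only one side of $j$, which proves (2). Property (1) holds by construction. ∎

Extend these perturbations over $\tau\in[0,1]$, starting from a usual Floer perturbation at $\tau=0$. All orbits have the same parity, so every nontrivial perturbed Floer cylinder has index at least $2$. Breaking in the index zero family would leave a main component of index at most $-2$, which does not occur in a transverse one-parameter family. **Hence the counts at $\tau=0$ and $\tau=1$ agree.**

### 7.2. Orientations

The isomorphisms $G_X$ and $G_S$ identify both $\det D_X$ and $\det D_S$ with the line
$$\det(H^1/\mathcal V)\otimes\det\Psi^*.$$
Fix an orientation $\mathfrak o$ of this line.

The *reference operator* of a piece is the linear system obtained by taking all fields $\mathbb C^n$-valued, dropping $F$, and freezing the angles. On $X$, conjugation by the product of the rotations $\mathcal R_j$ decouples it into copies of $G_X$, together with one copy of $D_X$ if $a=0$. So for all angles it is invertible when $a\ge1$. When $a=0$, it becomes invertible once $D_X$ is replaced by $G_X$. For large $k$ the same holds on $S$, by patching. We orient reference operators canonically if $a\geq1$, and by $\mathfrak o$ if $a=0$.

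The linearization at any solution can be deformed, relative to the cuts and the ends, to a reference operator with a complex-linear operator on a sphere glued in. The sphere corrects the degree of the bundle. Its complex orientation then orients the linearization, as in the construction of coherent orientations [FH]. The deformations can be made separately on the two sides of a cut, so signs multiply under cutting.

Let $\mathcal Z(S)$ be the count on $S$, with these orientations, of index zero solutions asymptotic to iterates of $x$. Floer's coherent orientations are also compatible with deformations and with gluing in spheres. So they differ from ours by a single sign $\mathrm{sg}(S)$, which compares the two orientations of $\det D_S$. Thus, modulo $O(T^E)$,
$$\lambda_k=\mathrm{sg}(Z_k)\,\mathcal Z(Z_k),\qquad\alpha_k=\mathrm{sg}(P_k)\,\mathcal Z(P_k),\qquad\beta_k=\mathrm{sg}(P_k^\vee)\,\mathcal Z(P_k^\vee). \tag{7}$$

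**Lemma 9.** *For large $k$, the sign $\mathrm{sg}_k=\mathrm{sg}(P_k)\,\mathrm{sg}(P_k^\vee)$ is the same for all the orbits $x_i$.*

*Proof.* On the cone, $D_X$ is injective. Indeed, the energy identity for the quadratic Hamiltonian shows that an element of the kernel has $\partial_s\xi=0$, so it vanishes. Hence $\mathcal V=H^1$ and $\Psi\cong\operatorname{coker}D_X$.

The sign $\mathrm{sg}_k$ compares two orientations of
$$\det D_{P_k}\otimes\det D_{P_k^\vee}\cong(\det\Psi^*)^{\otimes2}.$$
The first is $\mathfrak o\otimes\mathfrak o$, which does not depend on $\mathfrak o$. The second is the product of the Floer orientations. Gluing all three pairs of ends identifies it with the complex orientation on a closed surface of genus two. There are no reordering signs, since all the orbits are even.

Both orientations are therefore defined for any hyperbolic system (4), without reference to $M$. Along a compact path of such systems, the cokernels of $D_X$ form a vector bundle, so $\Psi$ can be chosen continuously. For large $k$, the operators $G_{P_k}$ and $G_{P_k^\vee}$ stay invertible along the path. So the sign is constant along it.

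Let $B_i$ be the matrix in (4) for $x_i$, and choose $c>\max_i\sup_t\|B_i(t)\|$. Deform $B_i$ linearly to $B_i+cI$, and then linearly to $cI$. The system stays hyperbolic throughout, and the endpoint does not depend on $i$. ∎

### 7.3. Proof of Proposition 4

Let $t_{ab}$ be the signed, weighted count of perturbed index zero solutions of $[a,b]$ with end energies at most $h$ and no free interior ring. Each solution carries the weight $T^{\mathcal E^*}$. For $b=N+1$ the ends are asymptotic to iterates of $x$. Define $t'_{ab}$ in the same way for $S'$.

By Lemmas 7 and 8,
$$t_{ab},\,t'_{ab}=O(T^{(b-a-1)h_0}),\qquad t_{a,a+1},\,t'_{a,a+1}\in1+\Lambda_+\ \ (a\ge1),\qquad t_{ab}=t'_{ab}\ \ (b\le N). \tag{8}$$

Define $o_{N+1}=1$ and $o_a=\sum_{b>a}t_{ab}\,o_b$, and define $o_a'$ likewise. Cut each index zero solution on $S$ at all its free rings. By transversality every resulting piece has nonnegative index, so each has index zero. Lemma 8 and §7.2 give
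$$T^{C_0}\mathcal Z(S)=o_0+O(T^{Nh_0}),\qquad T^{C_0}\mathcal Z(S')=o'_0+O(T^{Nh_0}). \tag{9}$$

By (8), $o_a$ and $o_a'$ lie in $1+\Lambda_+$ for $a\ge1$. Put $\rho_a=o_a'/o_a\in1+\Lambda_+$. We claim that
$$\rho_{a+1}-\rho_a=O(T^{(N-a)h_0})\qquad(1\le a<N). \tag{10}$$
Expanding the identity $o_a'-\rho_ao_a=0$ and using (8) gives
$$\sum_{a<b\le N}t_{ab}\,o_b\,(\rho_b-\rho_a)=O(T^{(N-a)h_0}).$$
By downward induction on $a$, we have $\rho_b-\rho_{a+1}=O(T^{(N-b+1)h_0})$. So we may replace each $\rho_b$ in the sum by $\rho_{a+1}$. Since $\sum_{a<b\le N}t_{ab}o_b\in1+\Lambda_+$, this proves (10).

Finally, (8) and (10) give
$$o_0'-\rho_1o_0=\sum_{1\le b\le N}t_{0b}\,o_b\,(\rho_b-\rho_1)+O(T^{Nh_0})=O(T^{Nh_0}).$$
By (9) and the choice of $N$,
$$\mathcal Z(S')=\rho_1\,\mathcal Z(S)+O(T^E),\qquad\rho_1\in1+\Lambda_+.$$
Together with (7) and Lemma 9, this proves Proposition 4, and hence Theorems 2 and 1. ∎
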